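\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\operatorname{err}}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\Monge}{\textsc{Monge}}

\title{Nearly Optimal Depth for Iterated Monge Matrix Multiplication,\\ with Applications to LIS and Edit Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the min-plus product of $n$ Monge matrices with polynomially bounded integer entries is computed by uniform polynomial-size circuits of depth $(\log n)^{1+o(1)}$ with fan-in two, and of depth $O(\log n/\log\log n)$ with unbounded fan-in. The same bounds follow for the exact longest increasing subsequence (LIS), longest common subsequence (LCS) and edit distance problems. They improve the $O(\log^2 n)$ and $O(\log n)$ bounds of repeated squaring. The first bound is optimal up to the $o(1)$ in the exponent, and the second is optimal up to a constant factor.
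\end{abstract}

\section{Introduction}
The \emph{longest increasing subsequence} (LIS), the \emph{longest common subsequence} (LCS) and the \emph{edit distance} are textbook examples of dynamic programming. A basic question about them is how much of this dynamic programming is inherently sequential. Each is a shortest path problem in a grid, so repeated squaring gives Boolean circuits of polynomial size and depth $O(\log^2 n)$. That bound holds for shortest paths in any graph, and it makes no use of the grid.

The structure of the grid is captured by Monge matrices: each of the three problems is a min-plus product of $O(n)$ such matrices. Parallel algorithms have used this structure to make \emph{one} multiplication efficient, and have then arranged the multiplications in a tree of depth $\log n$ \cite{AALM90,CHS23,Koo24}. Koo \cite{Koo24} brought one multiplication of unit-Monge matrices down to $O(1)$ massively parallel rounds. He asked whether polynomially many matrices can be multiplied at once, and expected instead a conditional lower bound of $\Omega(\log n)$ rounds for LIS.

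We show that the tree of multiplications can be avoided even in the most restrictive parallel model, that of circuits with fan-in two. There the product of $n$ Monge matrices needs almost no more depth than the product of two. With unbounded fan-in we determine the depth of LIS, LCS and edit distance up to a constant factor.

\subsection{The Circuit Model}
Our circuits have AND, OR and NOT gates. The \emph{size} is the number of gates, and the \emph{depth} is the length of the longest path from an input to an output. All our circuit families are deterministic and \emph{uniform}: the $n$-th circuit can be generated in space $O(\log n)$.

We consider two conventions for the AND and OR gates. With \emph{fan-in two}, a depth bound gives a time bound on the EREW PRAM, and a round bound in the massively parallel computation (MPC) model for every amount of local memory. With \emph{unbounded fan-in}, depth corresponds to time on the CRCW PRAM \cite{SV84}. In both cases we minimize depth subject to polynomial size.

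\subsection{Previous works}
\paragraph{Monge matrix multiplication.}
Tiskin \cite{Tis} developed the theory of (sub)unit-Monge matrices and its connection to LIS and LCS. Cao, Huang and Su \cite{CHS23} multiply two such matrices in polylogarithmic span and near-linear work. Koo \cite{Koo24} does so in $O(1)$ MPC rounds with polynomially small local memory, by merging polynomially many subproblems in one step. This gives $O(\log n)$ rounds for LIS.

\paragraph{LIS, LCS and edit distance.}
Apostolico, Atallah, Larmore and McFaddin \cite{AALM90} compute edit distance in $O(\log^2 n)$ CREW time with near-quadratic work. A technical report of Allender, Chauhan, Datta and Mukherjee \cite{ACDM19} states an $O(\log n)$-time CREW bound, which implies neither of our bounds. Kiyomi et al.\ \cite{KOOST18} note that LIS can be computed in space $O(\log^2 n)$ by Savitch's method, and ask about logarithmic space and NL-hardness. For these problems we know of no published polynomial-size circuits of depth $o(\log^2 n)$ with fan-in two, or of depth $o(\log n)$ with unbounded fan-in.

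\paragraph{Paths in grids.}
Allender et al.\ \cite{ABCDR09} study the complexity of reachability in layered grid graphs, the unweighted case of our problem. Chang and Zheng \cite{CZ24} approximate distances in embedded planar graphs in $O(1)$ MPC rounds. Barenboim, Filtser, Filtser and Fischer \cite{BFFF26} compute the discrete Fr\'echet distance in $O(\log n)$ CRCW time with almost quadratic work. For general layered graphs, Rossman \cite{Ros14} proved that repeated squaring has optimal unbounded fan-in depth when the number of layers is small.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|c|c|c|}
\hline
\bf Reference & \bf Model & \bf Depth or rounds & \bf Size, work or memory\\ \hline
\cite{AALM90} & CREW PRAM & $O(\log^2 n)$ & near-quadratic\\ \hline
\cite{Koo24} (LIS) & MPC, local memory $n^{\delta}$ & $O(\log n)$ & near-linear\\ \hline
Repeated squaring & fan-in two & $O(\log^2 n)$ & polynomial\\ \hline
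\bf This paper & fan-in two & $(\log n)^{1+o(1)}$ & polynomial\\ \hline
Repeated squaring & unbounded fan-in & $O(\log n)$ & polynomial\\ \hline
\bf This paper & unbounded fan-in & $\Theta(\log n/\log\log n)$ & polynomial\\ \hline
\end{tabular}
\caption{Exact parallel algorithms for LIS, LCS and edit distance.}
\end{table}

\subsection{Our contribution}
Our main result concerns arbitrary Monge matrices, which need not be unit-Monge.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $A_1,\dots,A_k$ be conformable Monge matrices, where $k$, the dimensions and the absolute values of the integer entries are at most $n^{O(1)}$. Their min-plus product, together with a shortest path attaining each entry, is computed by uniform circuits of size $n^{O(1)}$ and
\begin{enumerate}
\item[(a)] depth $\log n\cdot 2^{O(\sqrt{\log\log n})}$ with fan-in two;
\item[(b)] depth $O(\log n/\log\log n)$ with unbounded fan-in.
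\end{enumerate}
\end{theorem}

For the three sequence problems, this nearly settles the depth in the first model and settles it in the second.

\begin{theorem}\label{thm:lis}
LIS, LCS and edit distance on inputs of length $n$ can be solved exactly, with an optimal subsequence or alignment, within the bounds of Theorem~\ref{thm:main}. Conversely, polynomial-size circuits for any of them need depth $\Omega(\log n)$ with fan-in two, and depth $\Omega(\log n/\log\log n)$ with unbounded fan-in.
\end{theorem}

A \emph{layered planar digraph} is given with linearly ordered layers, and its edges go from one layer to the next without crossing.

\begin{corollary}\label{cor:more}
The bounds of Theorem~\ref{thm:main} also hold for reachability and shortest paths in layered planar digraphs, weighted edit distance and dynamic time warping, all with polynomially bounded integer costs. They hold as well for the discrete Fr\'echet distance of integer point sequences, semi-local LIS and LCS, and the product of $n$ subunit-Monge matrices.
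\end{corollary}

The circuit bounds carry over to other models. In the PRAM and MPC statements below, the processors are given the wiring of the circuit, which depends only on $n$.

\begin{corollary}\label{cor:models}
Let $d(n)=\log n\cdot2^{O(\sqrt{\log\log n})}$. With polynomially many processors, all the problems above can be solved in CRCW time $O(\log n/\log\log n)$, in EREW time $d(n)$, and in $O(1+d(n)/\log S)$ MPC rounds with local memory $O(S)$, for every $S\ge2$. They also have Boolean formulas of size $2^{d(n)}$ and deterministic algorithms in space $d(n)$.
\end{corollary}

For $S=n^\delta$ this gives $(\log n)^{o(1)}$ rounds. So the lower bound anticipated in \cite{Koo24} fails when polynomially many machines are allowed. Our polynomials are large, however, and we do not match the work or total memory of \cite{AALM90,CHS23,Koo24}.

\subsection{Technical Overview}
\textbf{Warmup: from a large instance to small ones.}
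Write $w=\Theta(\log n)$. Repeated squaring has $w$ phases, each of depth $O(w)$ with fan-in two. We show that, for any $J$, only $O(J)$ phases are needed if each phase may also solve Monge instances of size about $n^{O(1/J)}$. For fan-in two this gives a recurrence of the form
\[
\mathrm{depth}(w)\le O(J)\cdot\bigl(w+\mathrm{depth}(O(w/J))\bigr),
\]
whose solution is $w^{1+o(1)}$. For unbounded fan-in we take $J=w/\log w$. The small instances then have polylogarithmic size and are solved by brute force.

To see where small instances come from, view the matrices as a layered graph, and mark $n^{1/J}$ equally spaced layers between a source $s$ and a target $t$. Suppose that distances are known up to an error $\Delta$, and we want the $s$--$t$ distance up to a smaller error. We would like to keep only a few vertices in each marked layer. This is not just a matter of discarding bad vertices, since all of them may be within $\Delta$ of optimal.

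Let $y$ be a vertex on a shortest path, and let $g$ and $f$ lie above the path, before and after $y$ respectively. By the Monge property, a vertex below $y$ that is as good as $y$ for travelling from $g$ to $f$ is also as good for travelling from $s$ to $t$. So $y$ can be replaced by the lowest vertex with about the same value for $(g,f)$. For fixed $g$ and $f$ there are few such vertices, because there are few possible values. We need a small set of candidates for $g$ and $f$, which we call \emph{references}, and accurate distances between them and $y$. We obtain both by placing references next to the pairs whose distances are not yet accurate.

\textbf{Bounding the number of phases.}
An attempt to improve a distance can fail for three reasons: a coarser estimate is missing, an estimate for a shorter range of layers is missing, or too many references are needed. Removing these obstacles by nested loops would multiply the numbers of phases. We instead run all attempts, for all pairs and all accuracies, in every phase.

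The analysis follows failures backwards in time. It keeps a family of unfinished pairs whose shortest paths are well separated from each other. A missing coarse estimate shrinks the family only in proportion to the loss of accuracy. A need for many references makes the family much larger. Since the family can never be larger than a layer, the three costs add up to $O(J)$ phases.

Several ingredients have classical roots. Refining an approximate solution is the scaling method \cite{Gab85}, and overlapping the levels of a recursion is familiar from Cole's merge sort \cite{Col88}. Choosing one vertex per cost level resembles Thorup's portals \cite{Tho04}. Trading the number of phases against the size of a subproblem follows the spirit of \cite{SZ99,Koo24}.

\section{Preliminaries}

\subsection{Notations}
Logarithms are binary. A matrix $A$ with linearly ordered rows and columns is \emph{Monge} if
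\[
A(x,y)+A(x',y')\le A(x,y')+A(x',y)\qquad\text{whenever }x\le x',\ y\le y'.
\]
It suffices to check this for consecutive rows and columns. The property is preserved by transposing, by adding a function of the row or of the column, by deleting rows or columns, and by repeating a row or column next to itself.

Matrices $A_1,\dots,A_k$ define a graph with layers $V_0,\dots,V_k$, in which the edge from $x\in V_{i-1}$ to $y\in V_i$ costs $A_i(x,y)$. The vertices of a layer are numbered $1,2,\dots$ from \emph{lowest} to \emph{highest}. We write $D(u,v)$ for the distance from $u$ to a vertex $v$ in a later layer, and put $D(u,u)=0$. The min-plus product of the matrices is the restriction of $D$ to $V_0\times V_k$.

The problem $\Monge(w)$ is the following. We are given at most $2^w$ Monge matrices, with at most $2^w$ rows and columns each and integer entries in $[0,2^w]$. We must find a cheapest path from the first layer to the last. To prescribe the endpoints, delete the other vertices of these two layers. Adding a constant to a matrix removes negative entries. Repeating vertices and appending zero matrices pads an instance to any larger dimensions.

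\subsection{Basic tools}
The first two lemmas are standard consequences of submodularity \cite{Top78}. We write $\wedge$ and $\vee$ for the coordinatewise minimum and maximum.

\begin{lemma}[Products]\label{lem:product}
If all $A_i$ are Monge, then $D$ is Monge on $V_i\times V_j$ for all $i<j$.
\end{lemma}
\begin{proof}
Let $x\le x'$ and $y\le y'$. Take shortest paths $P$ from $x$ to $y'$ and $P'$ from $x'$ to $y$. Then $P\wedge P'$ goes from $x$ to $y$, and $P\vee P'$ goes from $x'$ to $y'$. By the Monge inequality in each layer, their total cost is at most that of $P$ and $P'$.
\end{proof}

\begin{lemma}[Envelopes]\label{lem:env}
Let $K\subseteq\mathbb Z^2$ be finite, nonempty and closed under $\wedge$ and $\vee$. Let $W:K\to\mathbb R$ satisfy $W(p\wedge q)+W(p\vee q)\le W(p)+W(q)$, and let $\lambda\ge0$. Then the \emph{$\lambda$-envelope}
\[
M(x,y)=\min_{(x',y')\in K}\bigl(W(x',y')+\lambda|x-x'|+\lambda|y-y'|\bigr)
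\]
is Monge.
\end{lemma}
\begin{proof}
Let $x_1\le x_2$ and $y_1\le y_2$. Let $p$ and $q$ attain the minima for $(x_1,y_2)$ and $(x_2,y_1)$. Use $p\wedge q$ for $(x_1,y_1)$ and $p\vee q$ for $(x_2,y_2)$. The sum of the $W$ terms does not increase. Neither does the sum of the other terms, since for $z_1\le z_2$ and all $\alpha,\beta$ we have $|z_1-\min(\alpha,\beta)|+|z_2-\max(\alpha,\beta)|\le|z_1-\alpha|+|z_2-\beta|$.
\end{proof}

Fix $w$ and $B\le2^{O(w)}$. An \emph{elementary step} performs $2^{O(w)}$ operations of the following kinds in parallel.
\begin{enumerate}
\item[(i)] Evaluate a function of $O(w)$ bits that is computable in space $O(w)$.
\item[(ii)] Take the AND or the OR of $2^{O(w)}$ bits.
\item[(iii)] Decide whether a subset of $\{1,\dots,2^{O(w)}\}$ has at most $\mu$ elements, where $\mu\le B^{O(1)}$, and if so list them in order.
\item[(iv)] Add at most $B$ numbers of $O(w)$ bits each.
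\end{enumerate}
A constant number of steps of kinds (i) and (ii) suffices to read a table at a computed index. The same is true for finding the minimum of $2^{O(w)}$ numbers of $O(w)$ bits, and for finding the first or last item with a given property.

\begin{lemma}[Elementary steps]\label{lem:elem}
An elementary step has fan-in-two circuits of size $2^{O(w)}$ and depth $O(w)$. If $B\le w^{O(1)}$, it also has unbounded fan-in circuits of size $2^{O(w)}$ and constant depth.
\end{lemma}
\begin{proof}
For (i) use disjunctive normal form, and (ii) is immediate. With fan-in two, (iii) and (iv) follow because iterated addition has polynomial size and logarithmic depth.

Now let $B\le w^{O(1)}$. A fan-in-two circuit of depth $O(\log w)$ can be cut into $O(1)$ slabs of at most $\log w$ levels. Each output of a slab depends on at most $w$ bits and can be written in disjunctive normal form. This gives (iv), and lets us count the ones among $w^{O(1)}$ bits.

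For (iii), which is well known (see \cite{FKPS85}), consider a set of at most $\mu$ elements. The product of their pairwise differences has $O(\mu^2w)$ bits, so some prime $p\le w^{O(1)}$ does not divide it. Try all $p$ in this range, check that reduction modulo $p$ is injective on the set, and count the image. The position of an element in the list is found by counting the smaller elements in the same way.
\end{proof}

\begin{lemma}[Brute force]\label{lem:brute}
$\Monge(w)$ has fan-in-two circuits of size $2^{O(w)}$ and depth $O(w^2)$. $\Monge(O(\log w))$ has unbounded fan-in circuits of size $2^{O(w)}$ and constant depth.
\end{lemma}
\begin{proof}
For the first claim, multiply the matrices in pairs $w$ times, keeping a shortest path with each entry. For the second, multiply them in groups of $\lceil\sqrt w\rceil$ by trying all $w^{O(\sqrt w)}$ choices of intermediate vertices. There are $w^{O(1)}$ matrices, so $O(1)$ repetitions suffice.
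\end{proof}

\section{Proof of the Main Theorem}
The theorem follows from the next lemma, which we prove in Sections~\ref{sec:table}--\ref{sec:phases}.

\begin{lemma}[Reduction]\label{lem:reduction}
There is a constant $C$ with the following property. Let $2\le J\le w$ be integers, let $b=\lceil w/J\rceil+\lceil\log w\rceil+5$, and let $B=2^b$. Then $\Monge(w)$ can be solved in $CJ$ phases. Each phase consists of $O(1)$ elementary steps and one batch of $2^{O(w)}$ independent calls to $\Monge(Cb)$.
\end{lemma}

\subsection{Preliminaries}\label{sec:table}
Let $R=2^{\lceil w/J\rceil}$, so that $B\ge32Rw$. Pad the instance to $k=R^J\le2^{2w}$ matrices of dimension $2^w$. Every path then costs at most $E=2^{3w}$.

A pair $(u,v)\in V_i\times V_j$ has \emph{level $0$} if $j=i+1$. It has \emph{level $h$}, for $1\le h\le J$, if $R^{h-1}$ divides both $i$ and $j$, and $R^{h-1}<j-i\le R^h$. From now on, a \emph{pair} is one that has a level. The pairs in $V_0\times V_k$ have level $J$.

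\paragraph{The table.}
For each pair we store a path $\pi(u,v)$ from $u$ to $v$ and integers $T(u,v)$ and $\err(u,v)$. The error is zero or a power of two. We maintain
\begin{equation}\label{eq:inv}
D(u,v)\le\operatorname{cost}(\pi(u,v))\le T(u,v)\le D(u,v)+\err(u,v).
\end{equation}
We also put $T(u,u)=\err(u,u)=0$. Initially, a pair of level $0$ stores its edge and the cost of that edge, with error $0$. Every other pair stores an arbitrary path, with $T=\err=E$. A pair is \emph{$\eps$-open} if its error is greater than $\eps$.

In each phase we make one \emph{attempt} for every pair $(s,t)$ of positive level and every power of two $\eps\in[1/2,E/2]$. All attempts read the table as it was at the start of the phase. An attempt either fails or returns a path, together with an integer bound on its cost that is at most $D(s,t)+\eps$. Each pair takes the result of its successful attempt with the smallest $\eps$, with error $\lfloor\eps\rfloor$, provided this lowers its error. This preserves \eqref{eq:inv}. Moreover, if $(s,t)$ is $\eps$-open after a phase, then its attempt for $\eps$ failed in that phase.

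\paragraph{One attempt.}
Fix $(s,t)$ of level $h\ge1$, and fix $\eps$. The attempt uses the parameters
\begin{gather*}
\eta=\eps/B^2,\qquad \Delta=B^5\eps,\qquad \tau=B\Delta,\qquad H=B^{15},\\
Z=B^{90},\qquad \eta_0=\eta/Z^2,\qquad \Gamma=5Z\tau.
\end{gather*}
Thus $\eta_0<\eta<\eps<\Delta<\tau<\Gamma$. We have not optimized the exponents.

The \emph{checkpoints} are $C_0=\{s\}$, then the layers strictly between $s$ and $t$ whose indices are divisible by $R^{h-1}$, denoted $C_1,\dots,C_{m-1}$, and finally $C_m=\{t\}$. Here $2\le m\le R$. A \emph{subpair} is an element of $C_i\times C_j$ with $i<j$. It is a \emph{step} if $j=i+1$. Steps have level $h-1$, and the other subpairs have level $h$.

The \emph{slack} of a subpair and of a checkpoint vertex are
\[
\sigma(u,v)=D(s,u)+D(u,v)+D(v,t)-D(s,t),\qquad \sigma(v)=\sigma(v,v).
\]
By the triangle inequality, $0\le\sigma(u),\sigma(v)\le\sigma(u,v)$. Also $\sigma(s,v)=\sigma(v,t)=\sigma(v)$. If a checkpoint vertex $z$ lies on a shortest path from $u$ to $v$, then $\sigma(u,z)$ and $\sigma(z,v)$ are at most $\sigma(u,v)$. By Lemma~\ref{lem:product}, $\sigma$ is Monge on each $C_i\times C_j$.

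Define $\ts$ like $\sigma$, with $T$ in place of $D$, and let $e(u,v)=\err(s,u)+\err(u,v)+\err(v,t)$. By \eqref{eq:inv},
\begin{equation}\label{eq:sandwich}
\ts(u,v)-e(u,v)\le\sigma(u,v)\le\ts(u,v)+\err(s,t).
\end{equation}

\subsection{Computing the references}\label{sec:ref}
The attempt performs three tests, and it fails exactly when one of them fails. The first two are as follows.
\begin{description}
\item[Test 1.] Every subpair with $\ts-e\le10\tau$ has error at most $\Delta$.
\item[Test 2.] Every step with $\ts-e\le\Gamma$ has error at most $\eta_0$.
\end{description}
Assume that both pass. By \eqref{eq:sandwich}, every subpair of slack at most $10\tau$ has error at most $\Delta$, and every step of slack at most $\Gamma$ has error at most $\eta_0$. In particular $\err(s,t)\le\Delta$. If $\sigma(u,v)\le10\tau$, then each of the three terms of $e(u,v)$ is at most $\Delta$. Hence, for subpairs and for single vertices,
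\begin{equation}\label{eq:est}
\sigma\le\ts+\Delta\ \text{ always},\qquad\text{and}\qquad\ts\le\sigma+3\Delta\ \text{ if }\sigma\le10\tau.
\end{equation}

Call a checkpoint vertex \emph{alive} if $\ts\le2\tau$. Call a subpair \emph{hard} if it is $\eta$-open and $\ts\le\tau$. By \eqref{eq:est}, a hard subpair has slack at most $\tau+\Delta$, and both of its ends are alive.

For a hard subpair $(u,v)\in C_i\times C_j$, let $u^-$ be the lowest $x\in C_i$ with $\ts(x,v)\le5\tau$. Then $u^-\le u$. The \emph{center} of $(u,v)$ is the unique integer in $[u^-,u]$ that is divisible by the highest power of two. Its \emph{row base} is the lowest alive vertex of $C_i$ at or above the center. Since $u$ is alive, the row base lies in $[u^-,u]$.

Reversing the order of the layers and transposing the matrices preserves the Monge property. We call this operation \emph{mirroring}. The \emph{column base} of $(u,v)$, a vertex of $C_j$, is given by the mirrored definition.
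\begin{description}
\item[Test 3.] For all $i<j$, the hard subpairs in $C_i\times C_j$ have at most $H$ distinct row bases and at most $H$ distinct column bases.
\end{description}
In the rest of this subsection and in the next two, we assume that all three tests pass.

The \emph{references} are $s$, $t$ and the following vertices, whenever they exist. For all $i<j$, each row base $c$ arising from $C_i\times C_j$, and each integer $0\le q\le9B$, take the highest $y\in C_j$ with $\ts(c,y)\le q\Delta$. Likewise, for each column base $c$ and each such $q$, take the highest $x\in C_i$ with $\ts(x,c)\le q\Delta$. There are at most $2R^2H(9B+1)+2\le B^{18}$ references.

\begin{lemma}\label{lem:ref}
Let $(u,v)\in C_i\times C_j$ be hard. There are references $v^\circ\in C_j$ and $u^\circ\in C_i$, with $v^\circ\ge v$ and $u^\circ\ge u$, such that $\sigma(u,v^\circ)$ and $\sigma(u^\circ,v)$ are at most $\sigma(u,v)+5\Delta$.
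\end{lemma}
\begin{proof}
By mirroring, it suffices to find $v^\circ$. Let $c$ be the row base, and let $y\in C_j$ lie on a shortest path from $c$ to $t$. Then $\sigma(c,y)=\sigma(c)\le2\tau+\Delta$. The Monge inequality gives
\begin{align*}
\sigma(c,v)+\sigma(u,y)&\le\sigma(c,y)+\sigma(u,v)&&\text{if }y\ge v,\\
\sigma(c,v)+\sigma(u^-,y)&\le\sigma(c,y)+\sigma(u^-,v)&&\text{if }y<v.
\end{align*}
In both cases $\sigma(c,v)\le7\tau+2\Delta$.

Let $q=\lceil\sigma(c,v)/\Delta\rceil+3\le9B$. By \eqref{eq:est}, $\ts(c,v)\le q\Delta$. So the reference $v^\circ$ defined by $c$ and $q$ exists, and $v^\circ\ge v$. It satisfies $\sigma(c,v^\circ)\le(q+1)\Delta\le\sigma(c,v)+5\Delta$. Finally, $c\le u$ and $v\le v^\circ$ give
\[
\sigma(u,v^\circ)-\sigma(u,v)\le\sigma(c,v^\circ)-\sigma(c,v)\le5\Delta.\qedhere
\]
\end{proof}

\subsection{Computing the portals}\label{sec:portals}
For a subpair $(u,v)$, let $T_2(u,v)$ be the minimum of $T(u,v)$ and of $T(u,z)+T(z,v)$ over all $z$ in checkpoints strictly between $u$ and $v$. Let $\pi_2(u,v)$ be the corresponding stored path or concatenation of two stored paths. Call $(u,v)$ \emph{easy} if $T_2(u,v)\le D(u,v)+2\eta$. The algorithm never needs to recognize easy subpairs.

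\begin{lemma}\label{lem:easy}
Suppose that $\sigma(u,v)\le\tau/2$ and $(u,v)$ is not easy. Then $(u,v)$ is not a step. On a shortest path from $u$ to $v$, let $z$ be the vertex in the checkpoint just before $v$, and $z'$ the vertex in the checkpoint just after $u$. Then $(u,z)$ and $(z',v)$ are hard.
\end{lemma}
\begin{proof}
A step of slack at most $\tau/2$ has error at most $\eta_0\le\eta$, so it is easy. This proves the first claim, and it also shows $\err(z,v)\le\eta$. If $\err(u,z)\le\eta$ as well, then $(u,v)$ would be easy. So $(u,z)$ is $\eta$-open, and $\ts(u,z)\le\tau/2+3\Delta\le\tau$. The argument for $(z',v)$ is mirrored.
\end{proof}

The \emph{anchors} are $s$, $t$ and the following vertices, whenever they exist. Choose $0<j<m$, a reference $g$ in a checkpoint before $C_j$, a reference $f$ in a checkpoint after $C_j$, and an integer $q$ with $|q|\le2\tau/\eta$. Take the lowest $y\in C_j$ with $F_{g,f}(y)\le q\eta$, where
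\[
F_{g,f}(y)=T(s,g)+T_2(g,y)+T_2(y,f)+T(f,t)-T(s,t).
\]
There are at most $R\cdot B^{36}(4B^8+1)+2\le B^{45}$ anchors.

\begin{lemma}\label{lem:anchor}
Let $(p,y)$ be hard, with $y\ne t$ and $\sigma(p,y)\le\Delta$. Then the checkpoint of $y$ contains an anchor $y'$ with $\sigma(p,y')\le\sigma(p,y)+5\eta$.
\end{lemma}
\begin{proof}
We first find a reference $f$ after $y$ such that $(y,f)$ is easy, $\sigma(y,f)\le\tau/2$, and
\begin{equation}\label{eq:fwd}
D(y',t)-D(y,t)\le D(y',f)-D(y,f)\qquad\text{for all }y'\le y\text{ in the checkpoint of }y.
\end{equation}
Start with $f=t$, for which \eqref{eq:fwd} holds and $\sigma(y,f)\le\Delta$. Suppose that $(y,f)$ is not easy. Let $z$ be the vertex just before $f$ given by Lemma~\ref{lem:easy}, so that $(y,z)$ is hard. Lemma~\ref{lem:ref} gives a reference $f'\ge z$ in the checkpoint of $z$ with $\sigma(y,f')\le\sigma(y,f)+5\Delta$. For $y'\le y$ we have
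\[
D(y',f)-D(y,f)\le D(y',z)-D(y,z)\le D(y',f')-D(y,f').
\]
The first inequality holds because $z$ is on a shortest path from $y$ to $f$, and the second is the Monge inequality. So \eqref{eq:fwd} holds for $f'$, and we replace $f$ by $f'$.

Each replacement moves $f$ one checkpoint closer to $y$, so there are fewer than $R$ of them. Throughout, $\sigma(y,f)\le(5R+1)\Delta\le\tau/2$, which justifies the use of Lemma~\ref{lem:easy}. The process therefore ends with $(y,f)$ easy.

Next we find a reference $g$ before $y$ such that $(g,y)$ is easy, $\sigma(g,y)\le\tau/2$, and
\begin{equation}\label{eq:bwd}
D(p,y')-D(p,y)\le D(g,y')-D(g,y)\qquad\text{for all }y'\le y\text{ in the checkpoint of }y.
\end{equation}
Since $(p,y)$ is hard, Lemma~\ref{lem:ref} gives a reference $g\ge p$ in the checkpoint of $p$ with $\sigma(g,y)\le6\Delta$. For this $g$, \eqref{eq:bwd} is the Monge inequality. Now run the mirrored replacement process. It preserves \eqref{eq:bwd}, and it keeps $\sigma(g,y)\le(5R+6)\Delta\le\tau/2$.

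Replacing $T$ and $T_2$ by $D$ in $F_{g,f}(y)$ gives $\sigma(g,y)+\sigma(y,f)-\sigma(y)$, which lies in $[0,\tau]$. The errors of $(s,g)$, $(f,t)$ and $(s,t)$ are at most $\Delta$. Hence $-\Delta\le F_{g,f}(y)\le\tau+2\Delta+4\eta$, and $q=\lceil F_{g,f}(y)/\eta\rceil$ is in the allowed range. The anchor $y'$ defined by $g,f,q$ satisfies $y'\le y$ and $F_{g,f}(y')\le F_{g,f}(y)+\eta$. Therefore
\[
D(g,y')+D(y',f)\le T_2(g,y)+T_2(y,f)+\eta\le D(g,y)+D(y,f)+5\eta.
\]
Adding \eqref{eq:fwd} and \eqref{eq:bwd} now gives $\sigma(p,y')-\sigma(p,y)\le5\eta$.
\end{proof}

A \emph{portal} is an alive checkpoint vertex that lies on $\pi_2(p,p')$ for some anchors $p$ and $p'$, with $p$ in an earlier checkpoint than $p'$. Let $Q_j$ be the set of portals in $C_j$. Then $|Q_j|\le Z$, $Q_0=\{s\}$ and $Q_m=\{t\}$.

\begin{lemma}\label{lem:portal}
There are portals $x_j\in Q_j$, for $0\le j\le m$, such that $\sigma(x_{j-1},x_j)\le\Delta$ for all $j\ge1$ and
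\[
\sum_{j=1}^m T(x_{j-1},x_j)\le D(s,t)+8R^2\eta.
\]
\end{lemma}
\begin{proof}
We construct anchors $s=p_0,p_1,\dots,p_r=t$ in increasing checkpoints, such that each $(p_i,p_{i+1})$ is easy and
\begin{equation}\label{eq:hop}
\sigma(p_i,p_{i+1})\le\sigma(p_i)+5R\eta.
\end{equation}
Since $\sigma(p_{i+1})\le\sigma(p_i,p_{i+1})$ and $r\le R$, all slacks met in the construction are at most $5R^2\eta\le\Delta$.

Given $p=p_i\ne t$, start with the anchor $y=t$, for which $\sigma(p,y)=\sigma(p)$. If $(p,y)$ is not easy, Lemma~\ref{lem:easy} gives a hard subpair $(p,z)$, with $z$ in the checkpoint just before $y$ and $\sigma(p,z)\le\sigma(p,y)$. Lemma~\ref{lem:anchor} gives an anchor $y'$ in that checkpoint with $\sigma(p,y')\le\sigma(p,y)+5\eta$. Replace $y$ by $y'$. After fewer than $R$ replacements $(p,y)$ is easy, and we put $p_{i+1}=y$.

We have $\sigma(p_i,p_{i+1})-\sigma(p_i)=D(p_i,p_{i+1})+D(p_{i+1},t)-D(p_i,t)$. Summing \eqref{eq:hop} thus gives $\sum_iD(p_i,p_{i+1})\le D(s,t)+5R^2\eta$. So the concatenation of the paths $\pi_2(p_i,p_{i+1})$ costs at most $D(s,t)+7R^2\eta$.

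Let $x_j$ be the vertex of this path in $C_j$. Each step $(x_{j-1},x_j)$ has slack at most $7R^2\eta\le\Delta$. By \eqref{eq:est} each $x_j$ is alive, and hence a portal. Each of these steps has error at most $\eta_0$, which adds at most $R\eta_0\le R^2\eta$ to the sum.
\end{proof}

\subsection{Solving the small instance}\label{sec:small}
It remains to find a good path through the portals. The estimates $T$ between portals need not be Monge, and they may be as large as $E$. We repair both defects.

In this subsection, identify each portal with its position $1,\dots,|Q_j|$ in $Q_j$. For $x\in Q_{j-1}$ and $y\in Q_j$, put
\[
W_j(x,y)=T(s,x)+D(x,y)-T(s,y),\qquad \tilde W_j(x,y)=T(s,x)+T(x,y)-T(s,y).
\]
Let $M_j$ and $\tilde M_j$ be their $\tau$-envelopes, with $K=Q_{j-1}\times Q_j$. The matrix $W_j$ is Monge, and so is $M_j$ by Lemma~\ref{lem:env}. The algorithm can compute $\tilde M_j$. It then forms
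\[
A'_j(x,y)=\lfloor\tilde M_j(x,y)/\eta_0\rfloor-4xy.
\]

\begin{lemma}\label{lem:small}
Each $A'_j$ is a Monge matrix with integer entries of absolute value $B^{O(1)}$. If $s=y_0,\dots,y_m=t$ is a cheapest path for $A'_1,\dots,A'_m$, then $\sum_jT(y_{j-1},y_j)\le D(s,t)+\eps$.
\end{lemma}
\begin{proof}
Portals are alive, so $\err(s,x)$ and $\err(s,y)$ are at most $\Delta$. Hence $W_j(x,y)$ differs by at most $\Delta$ from $D(s,x)+D(x,y)-D(s,y)=\sigma(x,y)-\sigma(y)$. It follows that
\[
\tilde W_j(x,y)\ge W_j(x,y)\ge-\Delta\qquad\text{and}\qquad\sigma(x,y)\le W_j(x,y)+3\tau.
\]
For the portals of Lemma~\ref{lem:portal}, we also get $W_j(x_{j-1},x_j)\le2\Delta$. So every entry of $M_j$ lies in $[-\Delta,3Z\tau]$.

A step that attains the minimum in an entry of $M_j$ therefore has $W_j\le3Z\tau$, and slack at most $\Gamma$. Its error is at most $\eta_0$. This proves $M_j\le\tilde M_j\le M_j+\eta_0$, and the bound on the entries of $A'_j$ follows.

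In particular, $\lfloor\tilde M_j/\eta_0\rfloor$ is within $1$ of the Monge matrix $M_j/\eta_0$. On consecutive rows and columns it violates the Monge inequality by at most $4$, and the term $-4xy$ compensates for this. So $A'_j$ is Monge.

Next, $|\eta_0A'_j-\tilde M_j|\le5Z^2\eta_0=5\eta$. Along any path, the sum of the $\tilde W_j$ telescopes to the sum of the $T$ values minus $T(s,t)$. Compare $(y_j)$ with $(x_j)$, using $\tilde M_j\le\tilde W_j$, Lemma~\ref{lem:portal} and $18R^2\eta\le\eps$:
\begin{equation}\label{eq:final}
\sum_j\tilde M_j(y_{j-1},y_j)\le\sum_j\tilde W_j(x_{j-1},x_j)+10R\eta\le D(s,t)-T(s,t)+\eps.
\end{equation}
Suppose that $\tilde M_j(y_{j-1},y_j)<\tilde W_j(y_{j-1},y_j)$ for some $j$. Then the minimum in this entry is attained at a different step, so the entry is at least $\tau-\Delta$. The left side of \eqref{eq:final} is then at least $\tau-R\Delta>\eps$, which is impossible since $T(s,t)\ge D(s,t)$. So $\tilde M_j=\tilde W_j$ along $(y_j)$. The left side of \eqref{eq:final} then equals $\sum_jT(y_{j-1},y_j)-T(s,t)$, and the claim follows.
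\end{proof}

After adding a constant to the entries and padding, $A'_1,\dots,A'_m$ is an instance of $\Monge(O(b))$. The attempt solves it by one call. It returns the concatenation of the paths $\pi(y_{j-1},y_j)$, with the cost bound $\sum_jT(y_{j-1},y_j)$.

Everything else in an attempt takes $O(1)$ elementary steps. Indeed, all numbers have $O(w)$ bits, and each test, base, reference, anchor, portal and matrix entry is defined by a constant number of lookups and searches over $2^{O(w)}$ tuples. Operation (iii) is needed only for Test~3 and for listing the portals. Operation (iv) is needed only for the returned cost bound. If a test fails, the result of the call is ignored.

\subsection{Bounding the number of phases}\label{sec:phases}
For two pairs $P=(u,v)$ and $P'=(u',v')$ with the same end layers, define their \emph{separation}
\[
X(P,P')=D(u,v')+D(u',v)-D(u,v)-D(u',v').
\]
By the Monge property, $X(P,P')>0$ forces either $u<u'$ and $v<v'$, or $u>u'$ and $v>v'$.

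An \emph{$\eps$-bundle} is a nonempty set $\mathcal F$ of $\eps$-open pairs with the same end layers, any two of which have separation greater than $\eps$. Here $\eps\in[1/2,E/2]$ is a power of two. A bundle has at most $2^w$ members. If its pairs have level $h$, then $h\ge1$, and we define its \emph{weight} to be
\[
|\mathcal F|\,\eps^2/Y^h,\qquad\text{where }Y=B^{465}.
\]

\begin{lemma}\label{lem:thin}
For every integer $q\ge1$, an $\eps$-bundle $\mathcal F$ has a subset of size at least $|\mathcal F|/q$ in which all separations are greater than $q\eps$.
\end{lemma}
\begin{proof}
Sort the pairs, which increases both coordinates, and keep every $q$-th one, starting with the first. For $u<u'$ and $v<v'$, the separation of $(u,v)$ and $(u',v')$ is the sum of the quantities
\[
D(x,y+1)+D(x+1,y)-D(x,y)-D(x+1,y+1)\ge0
\]
over $u\le x<u'$ and $v\le y<v'$. The rectangle between two kept pairs contains at least $q$ disjoint rectangles between consecutive pairs of $\mathcal F$. Each of these contributes more than $\eps$.
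\end{proof}

\begin{lemma}\label{lem:inherit}
Let $P$ and $P'$ have the same end layers. Let $G$ and $G'$ be subpairs of $P$ and $P'$ respectively, again with the same end layers. If each has slack at most $\rho$ in its own parent, then $X(G,G')\ge X(P,P')-2\rho$.
\end{lemma}
\begin{proof}
Write $P=(s,t)$, $P'=(s',t')$, $G=(u,v)$ and $G'=(u',v')$. Add the triangle inequalities
\[
D(s,t')\le D(s,u)+D(u,v')+D(v',t'),\qquad D(s',t)\le D(s',u')+D(u',v)+D(v,t).
\]
The right sides sum to $D(s,t)+D(s',t')+X(G,G')$ plus the two slacks.
\end{proof}

The next lemma extracts a witness from every failure.

\begin{lemma}\label{lem:fail}
If the attempt for $(s,t)$ and $\eps$ fails, then one of the following holds for the table that it read.
\begin{enumerate}
\item[(I)] For some power of two $\eps'\in[\Delta,E/2]$, there is an $\eps'$-open subpair of slack at most $11B\eps'$.
\item[(II)] There is an $\eta_0$-open step of slack at most $5\Gamma$.
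\item[(III)] Some $C_i\times C_j$ contains at least $H/B$ subpairs that are $\eta$-open, have slack at most $2\tau$, and have pairwise separations greater than $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a subpair $(u,v)$ violates Test~1 or Test~2. Among $(s,u)$, $(u,v)$, $(v,t)$ and $(s,t)$, let $G$ have the largest error, and write this error as $2\eps'$. It is positive, so $G$ is a subpair, $\eps'$ is a power of two, and $G$ is $\eps'$-open. By \eqref{eq:sandwich},
\[
\sigma(G)\le\sigma(u,v)\le\ts(u,v)-e(u,v)+8\eps'.
\]
If Test~1 is violated, then $\eps'\ge\Delta$ and $\sigma(G)\le10\tau+8\eps'\le11B\eps'$, which is (I). If Test~2 is violated and $2\eps'\le\Gamma$, then $\sigma(u,v)\le5\Gamma$, which is (II). If Test~2 is violated and $2\eps'>\Gamma$, then $\eps'\ge\Delta$ and $\sigma(G)\le10\eps'$, which is again (I).

Now suppose that Tests~1 and~2 pass and Test~3 fails. By mirroring, we may assume that some $C_i\times C_j$ has more than $H$ row bases. It then has more than $H$ distinct centers. At least $H/(w+1)\ge H/B$ of them are divisible by exactly the same powers of two. Choose one hard subpair for each of these centers.

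The intervals $[u^-,u]$ of the chosen subpairs are disjoint. To see this, note that between two of the centers lies an integer divisible by a higher power of two, and this integer belongs to neither interval.

Let $(u,v)$ and $(u',v')$ be two chosen subpairs, with the interval of the first below that of the second. Then $u<(u')^-$, so $\ts(u,v')>5\tau$. By \eqref{eq:est}, $\sigma(u,v')>5\tau-3\Delta$. Their separation is therefore
\[
\sigma(u,v')+\sigma(u',v)-\sigma(u,v)-\sigma(u',v')>5\tau-3\Delta-2(\tau+\Delta)>\eta.
\]
Hard subpairs are $\eta$-open and have slack at most $2\tau$, so (III) holds.
\end{proof}

\begin{lemma}\label{lem:weight}
If there is a bundle of weight $\omega$ after a phase, then there was a bundle of weight at least $B\omega$ before that phase.
\end{lemma}
\begin{proof}
Let $\mathcal F$ be an $\eps$-bundle of level $h$ after the phase. Every member failed its attempt for $\eps$. Assign to each member the witness subpairs given by Lemma~\ref{lem:fail}. Put $\eps'=\eta_0$ in case (II) and $\eps'=\eta$ in case (III).

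Classify the members by the case, the value of $\eps'$, and the end layers of the witnesses. All members have their checkpoints in the same layers, so there are at most $R^2(3w+3)\le B^2$ classes. Keep the largest class. Let $\rho$ be its slack bound from Lemma~\ref{lem:fail}. Let $\nu$ be the guaranteed number of witnesses per member, which is $H/B$ in case (III) and $1$ otherwise.

Thin the class using Lemma~\ref{lem:thin} with $q=\lceil(2\rho+\eps')/\eps\rceil$. Let $\mathcal F'$ consist of all witnesses of the remaining members. By Lemma~\ref{lem:inherit}, witnesses of different members have separation greater than $q\eps-2\rho\ge\eps'$, and in particular they are distinct. Witnesses of the same member have separation greater than $\eps'$ by (III). Hence
\[
|\mathcal F'|\ge\frac{\nu\,|\mathcal F|}{B^2q}.
\]
If $\eps'\ge1/2$, then $\mathcal F'$ is an $\eps'$-bundle before the phase. Otherwise it is a $\frac12$-bundle, because errors and separations are integers, and this only increases its weight. Its level is at most $h$, and equals $h-1$ in case (II). The ratio of its weight to $\omega$ is bounded below as follows.
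\begin{itemize}
\item In case (I), $q\le B^2\eps'/\eps$. The ratio is at least $(\eps'/\eps)/B^4\ge B$, since $\eps'\ge\Delta=B^5\eps$.
\item In case (II), $q\le B^{98}$ and $\eps'/\eps=B^{-182}$. The ratio is at least $Y\cdot B^{-364}/B^{100}=B$.
\item In case (III), $q\le B^7$ and $\eps'/\eps=B^{-2}$. The ratio is at least $B^{14}\cdot B^{-4}/B^{9}=B$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Suppose that some pair in $V_0\times V_k$ has positive error after $\ell$ phases. By itself it is a $\frac12$-bundle of weight $1/(4Y^J)$. By Lemma~\ref{lem:weight}, the initial table has a bundle of weight at least $B^\ell/(4Y^J)$. Every bundle has weight at most $2^wE^2=2^{7w}$. Since $b\ge w/J$, we get
\[
\ell\le(7w+2)/b+465J\le474J.
\]
So after $475J$ phases every pair in $V_0\times V_k$ stores a shortest path and its exact cost. We output the cheapest of these paths. The cost of a phase was accounted for in Section~\ref{sec:small}.
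\end{proof}

\subsection{Building the circuits}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each entry of the product is an instance of $\Monge(w_0)$ with $w_0=\Theta(\log n)$, and we solve these instances in parallel. We may assume that $w_0$ is large.

For (b), apply Lemma~\ref{lem:reduction} once, with $w=w_0$ and $J=\lceil w/\log w\rceil$. Then $b=O(\log w)$ and $B=w^{O(1)}$. By Lemmas~\ref{lem:elem} and~\ref{lem:brute}, each phase has constant depth and size $2^{O(w)}$. The total depth is $O(J)=O(\log n/\log\log n)$.

For (a), fix $J=2^{\lceil\sqrt{\log w_0}\rceil}$. Solve $\Monge(w)$ by Lemma~\ref{lem:brute} if $w\le J^2$, and recursively by Lemma~\ref{lem:reduction} otherwise. In the recursive case $\log w=O(w/J)$, so the calls have parameter $w'=O(w/J)$. Write the resulting depth as $w\cdot\phi(w)$. Lemma~\ref{lem:elem} bounds it by $O(J)\bigl(w+w'\phi(w')\bigr)$. Hence, for an absolute constant $C_1$,
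\[
\phi(w)\le C_1J+C_1\phi(w')\quad\text{if }w>J^2,\qquad\phi(w)\le C_1J^2\quad\text{if }w\le J^2.
\]
Since $w_0$ is large, $w'\le w/\sqrt J$. The recursion thus has $O(\sqrt{\log w_0})$ levels, and
\[
\phi(w_0)\le J^2\cdot C_1^{O(\sqrt{\log w_0})}=2^{O(\sqrt{\log w_0})}.
\]
A level with parameter $w$ multiplies the size by $2^{O(w)}$. The parameters decrease geometrically, so the total size is $2^{O(w_0)}=n^{O(1)}$.

In both constructions, a gate is named by one $O(w)$-bit index for each level of the recursion, which is $O(w_0)$ bits in all. Its type and its inputs are determined from these indices in space $O(w_0)$. So the circuits are uniform.
\end{proof}

\section{Applications}
In this section we freely use preprocessing and postprocessing of polynomial size and depth $O(\log n)$ with fan-in two. This includes comparing, adding, multiplying and counting. By cutting into slabs of $\log\log n$ levels, as in Lemma~\ref{lem:elem}, such a circuit also has polynomial size and depth $O(\log n/\log\log n)$ with unbounded fan-in.

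\subsection{Extension to layered planar digraphs}
\begin{lemma}\label{lem:planar}
Reachability and shortest paths in layered planar digraphs, with polynomially bounded integer costs, can be computed within the bounds of Theorem~\ref{thm:main}.
\end{lemma}
\begin{proof}
Keep only the layers from the source to the target, and delete the other vertices of the first and last of these layers. Let there be $k$ layers of edges, with costs in $[-U,U]$. If one of these layers has no edges, there is no path.

Otherwise, the edges between two consecutive layers do not cross, so they form a chain in $\mathbb Z^2$. Every function on a chain satisfies the hypothesis of Lemma~\ref{lem:env}. Let $A_i$ be the $\lambda$-envelope of the costs in the $i$-th layer, with $\lambda=2kU+1$. These matrices are Monge and have polynomially bounded entries.

Every path of the digraph costs at most $kU$, and it costs no more under the $A_i$. If a path under the $A_i$ uses an entry that is not the cost of an actual edge between its two vertices, then it costs at least $\lambda-kU>kU$. So the target is reachable if and only if the optimum under the $A_i$ is at most $kU$. In that case the optimal path is a shortest path of the digraph.
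\end{proof}

The \emph{alignment grid} has vertices $(i,j)$, with horizontal, vertical and diagonal edges to $(i+1,j)$, $(i,j+1)$ and $(i+1,j+1)$. Subdivide each diagonal edge at its midpoint. Layering by $i+j$ and ordering each layer by $j-i$ makes the grid, and each of its subgraphs, a layered planar digraph.

\subsection{Proof of Theorem~\ref{thm:lis}}
Edit distance is a shortest path problem in the alignment grid. For LCS, give horizontal and vertical edges cost $0$, and keep a diagonal edge, with cost $-1$, exactly when the two symbols agree. For the LIS of $a_1,\dots,a_n$, do the same, keeping the diagonal edge into $(i,j)$ exactly when $j=1+|\{l:a_l<a_i\}|$. In each case the shortest path gives an optimal solution, and Lemma~\ref{lem:planar} gives the upper bounds.

For the lower bounds, let $x\in\{0,1\}^n$ have $|x|$ ones. The LCS of $x$ and $1^n$ has length $|x|$, and their edit distance is $n-|x|$. Replace the $i$-th bit of $x$ by $(2i-1,2i)$ if it is $1$, and by $(2i,2i-1)$ otherwise. The resulting sequence has an LIS of length $n+|x|$.

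In all three cases, the last bit of the answer determines the parity of $x$. Parity depends on all $n$ bits, so it needs depth at least $\log n$ with fan-in two. With unbounded fan-in and polynomial size, it needs depth $\Omega(\log n/\log\log n)$ by H\aa stad's theorem \cite{Has86}. The same lower bound holds for time on a CRCW PRAM with polynomially many processors \cite{BH89}.\qed

\subsection{Proofs of Corollaries~\ref{cor:more} and~\ref{cor:models}}
\begin{proof}[Proof of Corollary~\ref{cor:more}]
Layered planar digraphs are covered by Lemma~\ref{lem:planar}. Weighted edit distance and dynamic time warping are shortest path problems in the alignment grid. For the discrete Fr\'echet distance, try every squared distance between two input points as a threshold, and test reachability among the grid vertices within that threshold. The semi-local problems consist of polynomially many ordinary instances.

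Finally, a subunit-Monge matrix is obtained from its sub-permutation matrix by counting, and it is Monge with entries in $[0,n]$. Apply Theorem~\ref{thm:main}, and recover the sub-permutation matrix of the product by taking differences of adjacent entries.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
A CRCW PRAM evaluates one level of an unbounded fan-in circuit in constant time \cite{SV84}. Unfolding a fan-in-two circuit of depth $d$ gives formulas of size $2^{O(d)}$. A uniform circuit of depth $d\ge\log n$ can be evaluated in space $O(d)$ \cite{Bor77}.

For the remaining claims, convert the circuit of part (a) to one with fan-out two, polynomial size and depth $O(d(n))$ \cite{HKP84}. Insert copy gates so that every wire joins consecutive levels. An EREW PRAM then evaluates one level in constant time.

For MPC, cut the circuit into slabs of $\lfloor\log S\rfloor$ levels, and assign a machine to each output of each slab. Every output of a slab depends on at most $S$ of its inputs, and every input influences at most $S$ of its outputs. So a slab takes one round with local memory $O(S)$.
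\end{proof}

\section{Discussion}
We have shown that the parallel depth of LIS, LCS and edit distance is $\Theta(\log n/\log\log n)$ with unbounded fan-in, and $(\log n)^{1+o(1)}$ with fan-in two. In both models, solving these problems exactly takes about as long as computing the parity of the input.

The main remaining question is whether they belong to $\mathsf{NC}^1$, that is, whether depth $O(\log n)$ suffices with fan-in two. Our recursion loses a constant factor at every level, and we do not know how to avoid this. It would also be interesting to reach our depth bounds with near-linear size for LIS and near-quadratic size for edit distance. Finally, our proof uses both the layers and the polynomial bound on the costs. We leave open the cases of general planar digraphs and of arbitrary real costs.

\end{document}
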